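\documentclass[12pt]{amsart}
\usepackage{esint,amssymb,amsmath,amsthm,enumerate}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Rectifiability of caloric measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the one-phase and two-phase problems for caloric measure $\omega$ on arbitrary open sets in $\RR^n\times\RR$. If $\omega$ is absolutely continuous with respect to the parabolic Hausdorff measure $\Haus^{n+1}$ on a set of finite $\Haus^{n+1}$ measure, then on that set $\omega$ is carried by countably many $\mathrm{Lip}(1,1/2)$ graphs with half a time derivative in BMO. If the caloric measures of two disjoint open sets are mutually absolutely continuous on a set, then on that set they are absolutely continuous with respect to $\Haus^{n+1}$ and are carried by such graphs. We also prove that the dimension of $\omega$ drops on uniformly non-flat Ahlfors regular boundaries.

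In the proofs, we replace the Green function by a Lipschitz majorant and identify the tangents of the majorant by means of a family of conservation laws. No singular integral estimates on the boundary are needed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\RR^{n+1}=\RR^n\times\RR$ be open and let $P\in\Omega$. The \emph{caloric measure} $\omega=\omega^P_\Omega$ represents at $P$ the solution of the Dirichlet problem for the heat equation $\Delta u=u_t$. Equivalently, it is the distribution of the point at which a Brownian path, started at $P$ and run backwards in time, first leaves $\Omega$; see \cite{Doob,Watson}. We discard any mass at infinity. Balls, distances, and Hausdorff measures $\Haus^s$ are defined with the parabolic norm
$$\|(X,t)\|=\max\{|X|,|t|^{1/2}\}.$$
Thus $\RR^{n+1}$ has dimension $n+2$, and the side of a smooth cylinder has dimension $n+1$. Badger and Genschaw \cite{BG} showed that the dimension of $\omega$ is at least $n$ and, under a mild regularity assumption, at most $n+2-\beta_n$ with $\beta_n>0$. In this paper we study the dimension $n+1$ in between. Which sets can carry a part of $\omega$ that behaves like surface measure?

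The answer involves a special class of graphs. A \emph{regular graph} is a set which, after a rotation in space, has the form
$$\{(x,\psi(x,t),t):(x,t)\in\RR^{n-1}\times\RR\},$$
where $\psi$ is Lipschitz for the parabolic norm and its half-order time derivative $D_t^{1/2}\psi$ lies in parabolic BMO. We call a measure \emph{rectifiable} if it is absolutely continuous with respect to $\Haus^{n+1}$ and is carried by countably many regular graphs. A \emph{vertical hyperplane} is an affine hyperplane parallel to the time axis. A closed set $\Sigma$ is \emph{uniformly non-flat}, with constants $A,\beta>0$, if for all $z\in\Sigma$, all $0<r<1$, and all vertical hyperplanes $V\ni z$,
$$A^{-1}r^{n+1}\le\Haus^{n+1}(\Sigma\cap B_r(z))\le Ar^{n+1}\quad\text{and}\quad
\sup_{\Sigma\cap B_r(z)}d_V+\sup_{V\cap B_r(z)}d_\Sigma\ge\beta r.$$
Here $d_F$ denotes the distance to $F$. Our main result is the following.

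\begin{theorem}[rectifiability of caloric measure]\label{main}
Let $n\ge1$, let $\omega$ be a caloric measure of an open set $\Omega\subset\RR^{n+1}$, and let $E\subset\RR^{n+1}$ be a Borel set.
\begin{enumerate}[(i)]
\item If $\Haus^{n+1}(E)<\infty$ and $\omega\res E\ll\Haus^{n+1}$, then $\omega\res E$ is rectifiable.
\item Let $\hat\omega$ be a caloric measure of an open set disjoint from $\Omega$. If $\omega$ and $\hat\omega$ are mutually absolutely continuous on $E$, then $\omega\res E$ and $\hat\omega\res E$ are rectifiable.
\item If $\partial\Omega$ is uniformly non-flat with constants $A,\beta$, then $\omega$ is carried by a set of Hausdorff dimension at most $n+1-\kappa$, where $\kappa>0$ depends only on $n$, $A$, and $\beta$.
\end{enumerate}
\end{theorem}

\begin{remark}[interpretation of Theorem \ref{main}]
In (i) and (ii), nothing is assumed about connectivity, thickness of the complement, or regularity for the Dirichlet problem. In (ii), nothing is assumed about the size of $E$, and absolute continuity with respect to $\Haus^{n+1}$ is part of the conclusion. For example, suppose that $\partial\Omega$ meets every regular graph in an $\Haus^{n+1}$ null set. Then $\omega$ is singular to the caloric measures of the exterior of $\Omega$. If $\partial\Omega$ also has $\sigma$-finite $\Haus^{n+1}$ measure, then $\omega\perp\Haus^{n+1}$.

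Regular graphs are the natural class for the conclusion. Lewis and Murray \cite{LM} proved that caloric measure and surface measure are mutually absolutely continuous on a regular graph, while Kaufman and Wu \cite{KW} showed that they can be singular on a graph that is only Lipschitz. We make no claim in the converse direction. Even for harmonic measure, a rectifiable set can carry a singular part \cite{BJ}.
\end{remark}

For harmonic measure, statement (i) is a theorem of Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa, and Volberg \cite{AHM3TV}. Their proof rests on the solution of the David--Semmes problem in codimension one \cite{NTV}. For the heat equation, the closest results are due to Bortz, Hofmann, Martell, and Nystr\"om. They proved that a Lipschitz graph whose caloric measure is in $A_\infty$ is regular \cite{BHMN1}. They then proved that, under Ahlfors regularity and further background hypotheses, the weak-$A_\infty$ condition implies parabolic uniform rectifiability \cite{BHMN2}. These theorems, like the earlier work on flat domains \cite{HLN}, assume estimates at every location and scale.

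For harmonic measure, statement (ii) was proved in the plane by Bishop \cite{Bishop}, who conjectured it in higher dimensions. Kenig, Preiss, and Toro \cite{KPT} found the dimension of the set of mutual absolute continuity for NTA domains. The conjecture was settled in \cite{AMT,AMTV}, using a theorem on Riesz transforms \cite{GT}. Mourgoglou and Puliatti \cite{MP} took up the caloric problem. Under regularity and nondegeneracy hypotheses, they showed that $\omega\res E$ has dimension $n+1$ and flat tangent measures. To our knowledge, absolute continuity and rectifiability remained open. Statement (iii) is a caloric counterpart of a theorem of Azzam \cite{Azzam}; see \cite{CT} for recent progress on harmonic measure.

The method of \cite{BG} adapts Bourgain's argument \cite{Bourgain} to the heat equation. It has three parts. First, the heat potential of a Frostman measure is compared with caloric measure, which gives an alternative between small content and large caloric measure \cite[Lemma 5.1]{BG}. Second, a dense field of obstacles forces caloric measure to decay through nested regions \cite[Lemma 5.3]{BG}. Third, a loss in sums of square roots is converted into a dimension bound \cite[Theorem 2.10]{BG}. In \S\ref{sec:one}, we use an argument resembling the first at the exponent $n+1$ to show that the Green function grows at most linearly from most points of $E$. In \S\ref{sec:two}, we use an iteration resembling the second to keep the two phases in balance. In \S\ref{sec:drop}, we use the first and third to prove (iii).

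Two further steps are needed. Away from the good part of $E$, the gradient of the Green function is uncontrolled. In \S\ref{sec:tame}, we remove this difficulty by passing to the largest subtemperature below a multiple of the distance to the good part. This majorant is Lipschitz and retains the measure that we wish to study. We then attach a conservation law to each homogeneous polynomial of degree at least two in its gradient. In \S\ref{sec:graphs}, we differentiate these laws with respect to the Riesz measure. This shows that the majorant has a unique tangent at almost every point of its zero set, with no lower density assumption.

For the polynomial $|p|^2$, the law yields a square function estimate. Such estimates for Green functions, proved by integration by parts, appear in \cite{LV,LN,BHMN1}, and the idea of deducing regularity of a graph from them comes from \cite{BHMN1}. The two-phase argument follows \cite{KPT,MP} in blowing up to a polynomial, and it uses Caffarelli's monotonicity formula \cite{Caf}. For harmonic measure, the fact that almost monotone density ratios cannot tend to zero is proved in \cite{LT} by means of Riesz transforms.

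\section{Preliminaries I: geometric measure theory}\label{sec:gmt}

\subsection{Densities}
We write $B_r(z)$ for the open ball, $B_r=B_r(0)$, and $\delta_r(X,t)=(rX,r^2t)$. The word \emph{Lipschitz} always refers to the parabolic norm. The symbols $\nabla$, $D^2$, $\Delta$, and $\dv$ act in the space variables. Unless stated otherwise, $C$ depends only on $n$. For a Radon measure $\mu$, put
$$\Theta^*(\mu,z)=\limsup_{r\to0}\frac{\mu(B_r(z))}{r^{n+1}},\qquad \Reg(\mu)=\{z:0<\Theta^*(\mu,z)<\infty\}.$$
Let $S_V$ be Euclidean surface measure on a vertical hyperplane $V$. We say that $\mu$ is \emph{flat} at $z$ if the measures $r^{-(n+1)}\mu(z+\delta_r\,\cdot)$ converge weakly, as $r\to0$, to a positive multiple of $S_V$ for some $V\ni0$.

\begin{lemma}[basic facts]\label{density}
Let $\mu$ be a Radon measure.
\begin{enumerate}[(a)]
\item Let $\eta$ be a signed Radon measure, and let $f$ be the density of its absolutely continuous part with respect to $\mu$. Then $|\eta-f(z)\mu|(B_r(z))=o(\mu(B_r(z)))$ for $\mu$-a.e.~$z$.
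\item We have $\mu\res\Reg(\mu)\ll\Haus^{n+1}$. If $\Haus^{n+1}(E)<\infty$ and $\mu\res E\ll\Haus^{n+1}$, then $\mu(E\setminus\Reg(\mu))=0$.
\item For $\mu$-a.e.~$z$, we have $\limsup_{r\to0}r^{-(n+3)}\mu(B_r(z))=\infty$.
\end{enumerate}
\end{lemma}

Part (a) holds because parabolic balls satisfy the Besicovitch covering theorem \cite{Itoh}. Parts (b) and (c) follow from the usual comparison between upper densities and Hausdorff measures, as in \cite[Chapter 6]{Mattila}, together with $\Haus^{n+3}\equiv0$.

\subsection{Regular graphs}
For $y=(x,t)\in\RR^{n-1}\times\RR$, put $y_\tau=(x,t+\tau)$. A ball $I_R$ of radius $R$ in this space has measure comparable to $R^{n+1}$. The following criterion goes back to Strichartz \cite{Str}.

\begin{lemma}[test for regularity]\label{test}
Let $\psi:\RR^{n-1}\times\RR\to\RR$ be Lipschitz and constant outside a bounded set. Suppose that there is $M<\infty$ such that, for every ball $I_R$,
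\begin{equation}\label{carleson}
\int_{I_R}\int_0^R|\psi(y_{r^2})-\psi(y)|^2\,\frac{dr}{r^3}\,dy\le MR^{n+1}.
\end{equation}
Then $D_t^{1/2}\psi\in\mathrm{BMO}$.
\end{lemma}

\begin{proof}
Constants may depend on $\psi$. Center $I_R$ at $0$. Let $\chi(t)$ be a smooth cutoff equal to $1$ for $|t|\le4R^2$ and to $0$ for $|t|\ge9R^2$. Write $\psi-\psi(0)=\psi_1+\psi_2$, where $\psi_1=(\psi-\psi(0))\chi$. Recall that
$$\|D^{1/2}f\|_2^2=c\iint|f(t)-f(s)|^2|t-s|^{-2}\,ds\,dt.$$
Since $|\psi_1|\le CR$ for $|x|<R$, condition \eqref{carleson} gives $\int_{I_R}|D_t^{1/2}\psi_1|^2\le CR^{n+1}$. On $I_R$, we have
$$D_t^{1/2}\psi_2(x,t)=-c'\int\psi_2(x,s)|t-s|^{-3/2}\,ds.$$
Here $|\psi_2(x,s)|\le C|s|^{1/2}$ and $|\psi_2(x,s)-\psi_2(0,s)|\le CR$. Hence the oscillation of $D_t^{1/2}\psi_2$ on $I_R$ is at most $C\int_{|s|\ge4R^2}(R^2|s|^{-2}+R|s|^{-3/2})\,ds\le C$.
\end{proof}

\section{Preliminaries II: subtemperatures and caloric measure}\label{sec:heat}

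Put $\LL=\Delta-\partial_t$, and let $\Gamma$ be the heat kernel, extended by zero to $t\le0$. It satisfies $\Gamma(z)\le C\|z\|^{-n}$ and $|D^2\Gamma(z)|+|\partial_t\Gamma(z)|\le C\|z\|^{-n-2}$. A \emph{temperature} is a solution of $\LL h=0$. A \emph{subtemperature} is a locally integrable, upper semicontinuous function $u$ that satisfies the sub-mean value inequality on small heat balls. Its \emph{Riesz measure} is $\mu=\LL u\ge0$. We use the following standard facts, in which $u$ and $u_j$ are nonnegative subtemperatures; see \cite{Watson,Doob}.
\begin{enumerate}[(S1)]
\item We have $\sup_{B_r}u\le C\fint_{B_{2r}}u$ and $\mu(B_r)\le Cr^n\fint_{B_{2r}}u$.
\item If a ball $B$ is compactly contained in the domain of $u$, then $u+\Gamma*(\mu\res B)$ is a temperature in $B$.
\item A locally bounded sequence $u_j$ has a subsequence that converges in $L^1_\loc$ to a subtemperature $u$. If $u$ is continuous, then $(u_j-u)^+\to0$ locally uniformly along the subsequence.
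\item A temperature on $\RR^{n+1}$ of polynomial growth is a polynomial. It is constant if it is nonnegative, and it has the form $a\cdot X+b$ if it is $O(1+\|z\|)$.
\end{enumerate}
For a function or measure $w$, let $w_\epsilon=w*\rho_\epsilon$. Here $\rho_\epsilon$ is the parabolic rescaling of a fixed smooth, even probability density supported in $B_1$.

\begin{lemma}[Kato's inequality on the zero set]\label{kato}
Let $w\ge0$ be locally integrable and suppose that $\eta=\LL w$ is a signed Radon measure. If $K$ is compact and $w\le Md_K$ near $K$ for some $M$, then $\eta(K)\ge0$.
\end{lemma}

\begin{proof}
Let $O$ be a small neighborhood of $K$. Choose $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$ and $\chi=1$ near $K$. Let $\gamma$ be smooth and convex on $[0,\infty)$, with $\gamma'=-1$ on $[0,s]$ and $\gamma=0$ on $[2s,\infty)$. Since $\LL\gamma(w_\epsilon)\ge\gamma'(w_\epsilon)\eta_\epsilon$ and $0\le\gamma\le2s$,
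$$\int\big(\chi|\gamma'(w_\epsilon)|\big)*\rho_\epsilon\,d\eta\ge-C_\chi s.$$
For small $\epsilon$, the integrand takes values in $[0,1]$, equals $1$ on $K$, and vanishes outside $O$. Thus $\eta(K)+|\eta|(O\setminus K)\ge-C_\chi s$. Let $s\to0$, and then shrink $O$ to $K$.
\end{proof}

The next lemma is a version of Caffarelli's formula \cite{Caf}. It rests on an inequality of Beckner, Kenig, and Pipher; see \cite{CK} and \cite[Chapter 12]{CS}. If $f\in H^1(\Gamma(X,\tau)\,dX)$ changes sign, then
\begin{equation}\label{bkp}
\frac{\int|\nabla f^+|^2\,\Gamma(X,\tau)\,dX}{\int(f^+)^2\,\Gamma(X,\tau)\,dX}+\frac{\int|\nabla f^-|^2\,\Gamma(X,\tau)\,dX}{\int(f^-)^2\,\Gamma(X,\tau)\,dX}\ge\frac1\tau.
\end{equation}
(The general case follows from that of smooth $f$ by approximation.)

\begin{lemma}[monotonicity]\label{mono}
Let $u,\hat u\ge0$ be bounded subtemperatures on $\RR^n\times(-T,0)$ with $u\hat u=0$ a.e. Put $H(\tau)=\int u(X,-\tau)^2\,\Gamma(X,\tau)\,dX$, and define $\hat H$ in the same way. Then $\tau^{-2}H(\tau)\hat H(\tau)$ agrees a.e.~with a nondecreasing function on $(0,T)$.
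\end{lemma}

\begin{proof}
Test the inequality $\LL(u^2)\ge2|\nabla u|^2$ against $\Gamma(X,-t)$ times a function of $t$. This shows that $H$ is essentially nondecreasing and that $H'\ge2\int|\nabla u|^2\,\Gamma\,dX$. The same holds for $\hat H$. Apply \eqref{bkp} to $u-\hat u$ on almost every time slice. We obtain $(\log H\hat H)'\ge2/\tau$ on the interval where $H\hat H>0$.
\end{proof}

Let $\omega=\omega^P_\Omega$. The \emph{Green function} is
\begin{equation}\label{green}
G(z)=\Gamma(P-z)-\int\Gamma(\zeta-z)\,d\omega(\zeta)\qquad(z\ne P).
\end{equation}
By the strong Markov property, $G$ is a density for the expected time that the path spends in a set before it leaves $\Omega$. Hence $G\ge0$ a.e.~and $G=0$ a.e.~outside $\Omega$. Since $G$ is upper semicontinuous, $G\ge0$ everywhere.

It is convenient to reverse time. Let $u$ and $\mu$ be the images of $G$ and $\omega$ under $(X,t)\mapsto(X,-t)$. We call $(u,\mu)$ the \emph{Green pair} of $\omega$. Away from the reflected pole, $u$ is a nonnegative subtemperature with Riesz measure $\mu$. The measure $\mu$ is carried by times strictly later than the reflected pole, and $u$ is bounded on every half-space $\{t>t_1\}$ that begins after it. All notions in Theorem \ref{main} are invariant under this reflection.

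\section{Tame subtemperatures and conservation laws}\label{sec:tame}

\begin{definition}
A function $\phi\ge0$ on an open set is an \emph{$L$-obstacle} if it is $L$-Lipschitz and $\LL\phi\le L^2/\phi$ on $\{\phi>0\}$ in the sense of distributions. A function is \emph{$L$-tame} if it is both an $L$-obstacle and a subtemperature.
\end{definition}

The inequality for an obstacle says that $\phi+(L^2/\inf_B\phi)\,t$ is a supertemperature on every small ball $B$ in $\{\phi>0\}$. It follows that an infimum of $L$-obstacles is an $L$-obstacle. The function $N(X,t)=(|X|^4+t^2)^{1/4}$ is a $C$-obstacle by homogeneity. Therefore, for every nonempty closed set $F$,
$$\phi_F=\inf_{\zeta\in F}N(\cdot-\zeta)\quad\text{is a $C$-obstacle with}\quad d_F\le\phi_F\le2d_F.$$

\begin{lemma}[tame majorant]\label{majorant}
Let $u\ge0$ be a subtemperature and let $\phi$ be an $L$-obstacle on $B_4$, with $u\le\phi\le L$. Then there is a $3L$-tame function $W$ on $B_1$ with $u\le W\le\phi$.
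\end{lemma}

\begin{proof}
Extend $\phi$ to an $L$-Lipschitz function from $\RR^{n+1}$ to $[0,L]$. Put
$$\varrho(X,t)=\max\{|X|,(t^-)^{1/2}\}\quad\text{and}\quad q=2L(\varrho-2)^+.$$
The function $q$ is convex in $X$ and nonincreasing in $t$, so it is a subtemperature. Let $W$ be the supremum of all subtemperatures on $\RR^{n+1}$ that lie below $\phi+q$.

One competitor equals $\max\{u\mathbf 1_{\{t\le4\}},q\}$ on $\{\varrho<4\}$ and equals $q$ on $\{\varrho>3\}$. The two formulas agree on the overlap, because $q>L$ there. Hence $u\le W\le\phi$ on $B_1$. If $w$ is a competitor, then so is $w(\cdot+\zeta)-3L\|\zeta\|$. Hence $W$ is $3L$-Lipschitz, and is therefore a subtemperature. By Poisson modification in small cylinders, $W$ is a temperature on $\{W<\phi+q\}$.

Let $B$ be a small ball in $B_1\cap\{W>0\}$, and put $f=L^2/\inf_BW$. Then $\phi+ft$ is a supertemperature on $B$. At a point where $W=\phi$, the function $W+ft$ inherits the super-mean value inequality from $\phi+ft$. Near any other point of $B$, we have $\LL(W+ft)=-f\le0$. Thus $\LL W\le f$ on $B$. Since $B$ is arbitrary, $W$ is $3L$-tame.
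\end{proof}

For the rest of this section, $W$ is $L$-tame in an open set $U$ and $\nu=\LL W$. We record four elementary properties.
\begin{itemize}
\item The class of $L$-tame functions is closed under locally uniform limits and under the rescalings $W(z+\delta_r\,\cdot)/r$.
\item If $B_{2r}(z)\subset U$, then $\nu(B_r(z))\le CLr^{n+1}$. To see this, test $W-W(z)$ against a cutoff.
\item On $\{W>0\}$, the measure $\nu$ has a locally bounded density. Hence $D^2W$ and $W_t$ are locally square integrable there.
\item The mollifications $W_\epsilon$ are $CL$-tame. Indeed, if $W(z)\le2L\epsilon$, then $W_\epsilon(z)\le3L\epsilon$ and $\nu_\epsilon(z)\le CL/\epsilon$. Otherwise, $W$ lies between $W(z)/2$ and $2W(z)$ on $B_\epsilon(z)$.
\end{itemize}

Let $\Psi$ be a homogeneous polynomial on $\RR^n$ of degree $k\ge2$. Below, $\Psi$ and its derivatives $\Psi_i,\Psi_{ij}$ are evaluated at $\nabla W$. Subscripts on $W$ denote derivatives, and repeated indices are summed. Put
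$$c_k=\frac{k+1}{k-1},\qquad g=\Delta W-c_kW_t,\qquad Y_j=W(g\Psi_j-\Psi_iW_{ij})\mathbf 1_{\{W>0\}},$$
and define
\begin{equation}\label{defD}
\DD_\Psi W=\dv(\Psi\nabla W+Y)+c_k\,\partial_t(W\Psi).
\end{equation}
When $\Psi(p)=|p|^2$, we write $\DD W$. Lemma \ref{square} will show that $Y$ is locally integrable, so that \eqref{defD} is a distribution.

\begin{lemma}[conservation laws]\label{law}
If $W$ is smooth, then
\begin{equation}\label{identity}
\DD_\Psi W=(k+1)\Psi\,\nu+W\Psi_{ij}\,(gW_{ij}-W_{il}W_{jl}),
\end{equation}
\begin{equation}\label{cubic}
\DD W+2W|D^2W|^2\le\big(3|\nabla W|^2+\tfrac94W\nu\big)\nu.
\end{equation}
\end{lemma}

\begin{proof}
By the product rule and Euler's relation $\Psi_iW_i=k\Psi$,
\begin{align*}
\partial_j(\Psi W_j-W\Psi_iW_{ij})&=\Psi\Delta W-W\Psi_{ij}W_{il}W_{jl}-W\Psi_i\,\partial_i\Delta W,\\
\partial_j(Wg\Psi_j)&=k\Psi g+W\Psi_{ij}W_{ij}\,g+W\Psi_i\,\partial_ig,\\
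c_k\,\partial_t(W\Psi)&=c_k\Psi W_t+c_kW\Psi_i\,\partial_iW_t.
\end{align*}
Add the three lines. The last terms cancel, and the first terms sum to $(k+1)\Psi(\Delta W-W_t)$. This proves \eqref{identity}. If $\Psi=|p|^2$, then $g=3\nu-2\Delta W$, and the right side of \eqref{identity} is
$$3|\nabla W|^2\nu+W\big(6\nu\Delta W-4(\Delta W)^2\big)-2W|D^2W|^2.$$
Now use $6ab-4b^2\le\frac94a^2$.
\end{proof}

\begin{lemma}[square function estimate]\label{square}
Let $\sigma$ be the measure with density $W(|D^2W|^2+W_t^2)$ on $\{W>0\}$ and with no mass on $\{W=0\}$. If $B_{2r}(z)\subset U$, then
$$\sigma(B_r(z))\le CL^2r^n\big(Lr+W(z)\big).$$
\end{lemma}

\begin{proof}
By mollification and weak lower semicontinuity, we may assume that $W$ is smooth on $B_{3r/2}(z)$. Let $\chi$ be a standard cutoff between $B_r(z)$ and $B_{3r/2}(z)$, and test \eqref{cubic} against $\chi^2$. The right side of \eqref{cubic} is at most $CL^2\nu$. For $\Psi=|p|^2$, we have $|Y|\le CLW|D^2W|+CL^3$. Therefore
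$$2\int W|D^2W|^2\chi^2\le CL^2r^n\big(Lr+W(z)\big)+CL\int W|D^2W|\,\chi|\nabla\chi|.$$
Absorb the last term using the Cauchy--Schwarz inequality. Finally, $WW_t^2\le CW|D^2W|^2+CL^2\nu$.
\end{proof}

Let $Z(W)$ be the Borel set of points $z$ at which $\sup_{B_r(z)}W=o(r)$.

\begin{proposition}[the laws for tame functions]\label{limit}
Let $W$ be $L$-tame in $U$.
\begin{enumerate}[(a)]
\item If $W^{(j)}$ are $L$-tame and $W^{(j)}\to W$ locally uniformly, then $\DD_\Psi W^{(j)}\to\DD_\Psi W$ as distributions.
\item The distribution $\DD_\Psi W$ is a signed Radon measure.
\item We have $\DD W\le CL^2\,\nu\res(U\setminus Z(W))$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For every test function $\chi$,
$$2\int\chi|\nabla W|^2=\int W^2(\Delta+\partial_t)\chi-2\int\chi W\,d\nu.$$
The right side is continuous under locally uniform convergence. Hence $\nabla W^{(j)}\to\nabla W$ strongly in $L^2_\loc$. Since the gradients are bounded, the same is true of any polynomial in them. By Lemma \ref{square}, $D^2W^{(j)}$ and $\partial_tW^{(j)}$ converge weakly in $L^2_\loc(\{W>0\})$. The field $Y$ is linear in these derivatives, so $Y^{(j)}\to Y$ weakly on $\{W>0\}$. On the part of a fixed compact set where $W\le s$, the Cauchy--Schwarz inequality and Lemma \ref{square} bound the integrals of $|Y^{(j)}|$ and $|Y|$ by a constant times $(s+o(1))^{1/2}$. Let $j\to\infty$ and then $s\to0$.

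(b) By Lemma \ref{square}, the right side of \eqref{identity} for $W_\epsilon$ is bounded in $L^1_\loc$, uniformly in $\epsilon$. Apply (a).

(c) Put $f^\epsilon=3|\nabla W_\epsilon|^2+\frac94W_\epsilon\nu_\epsilon$. Then $f^\epsilon\le CL^2$, and also
$$\sup_{B_\epsilon(z)}f^\epsilon\le C\epsilon^{-2}\sup_{B_{2\epsilon}(z)}W^2.$$
The last quantity tends to $0$ if $z\in Z(W)$. For a test function $\chi\ge0$, \eqref{cubic} gives
$$\langle\DD W_\epsilon,\chi\rangle\le\int(\chi f^\epsilon)*\rho_\epsilon\,d\nu.$$
Let $\epsilon\to0$, using (a) and dominated convergence.
\end{proof}

Under the rescaling $W(z+\delta_r\,\cdot)/r$, each of the measures $\nu$, $\sigma$, and $\DD_\Psi W$ is pulled back and multiplied by $r^{-(n+1)}$. We also note the basic example. If $W=(a\cdot X-b)^+$ with $a\ne0$, and $V=\{a\cdot X=b\}$, then
\begin{equation}\label{example}
\nu=|a|\,S_V\quad\text{and}\quad\DD_\Psi W=\Psi(a)|a|\,S_V.
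\end{equation}

\section{Tangent planes and regular graphs}\label{sec:graphs}

Let $W$ be $L$-tame in $U$, with Riesz measure $\nu$. We call $z\in U$ a \emph{wedge point} if there are a unit vector $e$ and numbers $\alpha>0$, $\alpha'\ge0$ such that
$$W(z+\zeta)=\alpha(X\cdot e)^++\alpha'(X\cdot e)^-+o(\|\zeta\|)\quad\text{as }\zeta=(X,t)\to0.$$
At a wedge point, $\nu$ is flat by \eqref{example}.

\begin{proposition}[uniqueness of tangents]\label{wedge}
For $\nu$-a.e.~$z\in\{W=0\}$, either $z\in Z(W)$ or $z$ is a wedge point.
\end{proposition}

\begin{proof}
Recall that $\nu(B_r(z))\le CLr^{n+1}$ and $\sigma(\{W=0\})=0$. By Lemma \ref{density}(a) and Proposition \ref{limit}(b), for $\nu$-a.e.~$z\in\{W=0\}$ there are numbers $f_\Psi$, indexed by the monomials $\Psi$ of degree at least two, such that
\begin{equation}\label{lebesgue}
\sigma(B_r(z))=o(r^{n+1})\quad\text{and}\quad|\DD_\Psi W-f_\Psi\nu|(B_r(z))=o(r^{n+1}).
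\end{equation}
Fix such a point $z\notin Z(W)$. A \emph{tangent} is a locally uniform limit $T$ of $W(z+\delta_r\,\cdot)/r$ along a sequence $r\to0$. Every sequence has a subsequence that gives a tangent, and $T(0)=0$.

\smallskip
\emph{Claim 1. There is a function $T_z$, depending only on $z$, of the form $(a_1\cdot X)^+$ or $(a_1\cdot X)^++(a_2\cdot X)^+$ with $a_2$ a negative multiple of $a_1\ne0$, such that every nonzero tangent is a translate of $T_z$.}

By \eqref{lebesgue}, $D^2T=0$ and $\partial_tT=0$ on $\{T>0\}$. On a component of $\{T>0\}$, the function $T$ therefore agrees with some $a\cdot X-b$, which vanishes on the boundary of the component. Since $T(0)=0$, we have $a\ne0$, and the component is the half-space $\{a\cdot X>b\}$. Two disjoint half-spaces have opposite normals. Thus a nonzero tangent is a sum of one or two terms $(a_i\cdot X-b_i)^+$.

By \eqref{lebesgue} and Proposition \ref{limit}(a), $\DD_\Psi T=f_\Psi\,\LL T$. Let $V$ be one of the hyperplanes $\{a_i\cdot X=b_i\}$. Let $\pi$ be the probability measure on $\RR^n\setminus\{0\}$ that gives mass proportional to $|a_i|$ to each $a_i$ whose hyperplane is $V$. By \eqref{example}, $\int\Psi\,d\pi=f_\Psi$ for every monomial of degree at least two. These numbers determine all moments of the finitely supported measure $|p|^2\,d\pi(p)$, so they determine $\pi$. Thus $\pi$ depends on neither $T$ nor $V$. In particular, a tangent cannot have two different hyperplanes, since that would force $a_1=a_2$. The claim follows.

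\smallskip
\emph{Claim 2. The function $\theta(r)=r^{-1}\sup_{B_r(z)}W$ satisfies $\liminf_{r\to0}\theta(r)>0$.}

Suppose not. Put $\alpha=\max_i|a_i|$, and fix $0<\gamma<\min\{\alpha,\limsup_{r\to0}\theta(r)\}$. Choose $s_j\to0$ with $\theta(s_j)\to0$. Since $\theta$ is continuous, for large $j$ there is a largest $r_j<s_j$ with $\theta(r_j)=\gamma$. The inequality $r_j\theta(r_j)\le s_j\theta(s_j)$ shows that $s_j/r_j\to\infty$. A tangent $T$ along $r_j$ is nonzero and satisfies $\sup_{B_R}T\le\gamma R$ for all $R\ge1$. But for a translate of $T_z$, the ratio $R^{-1}\sup_{B_R}T$ tends to $\alpha$ as $R\to\infty$. This is a contradiction.

\smallskip
\emph{Conclusion.} By Claim 2, no tangent vanishes on a neighborhood of $0$. The only translate of $T_z$ that vanishes at $0$, but not near $0$, is $T_z$ itself. Hence $T_z$ is the only tangent, and $z$ is a wedge point.
\end{proof}

It is easy to cover the wedge points by Lipschitz graphs. The square function estimate supplies the additional regularity in time.

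\begin{proposition}[covering by regular graphs]\label{graphs}
The set of wedge points of $W$ is contained in a countable union of regular graphs.
\end{proposition}

\begin{proof}
Let $\epsilon>0$ be small, depending only on $n$. Sort the wedge points according to approximate values of $\alpha$ and $e$ and according to the rate of convergence. Then cut the resulting sets into small pieces and take closures. After a rotation in space and multiplication of $W$ by a constant, it suffices to treat a compact set $K$ with the following property. There is $r_0>0$ such that $B_{2r_0}(z)\subset U$ for all $z\in K$, and
\begin{equation}\label{uniform}
|W(z+\zeta)-X_n|\le\epsilon\|\zeta\|\quad\text{whenever }z\in K,\ \zeta=(X,t)\in B_{r_0},\ X_n\ge0.
\end{equation}
Moreover, $\operatorname{diam}K\le\ell$, where $\ell/r_0$ is as small as we please. In this proof, constants other than those multiplying $\epsilon$ may depend on $W$.

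Write points as $(y,h)$, where $y\in\RR^{n-1}\times\RR$ and $h=X_n$. Since $W=0$ on $K$, \eqref{uniform} shows that $K$ is the graph of a $2\epsilon$-Lipschitz function $\psi$ on a compact set $K'$. Put $d=d_{K'}$. Extend $\psi$ by Whitney's formula, using one fixed point of $K'$ for all Whitney balls of radius larger than $\ell$. The extension is $C\epsilon$-Lipschitz, is constant outside a bounded set, has oscillation at most $C\ell$, and satisfies $|\partial_t\psi|\le C/d$ off $K'$. Apply \eqref{uniform} at the point of $K$ above a nearest point to $y$. If $\epsilon$ is small enough, we get
\begin{equation}\label{height}
|W(y,\psi(y)+s)-s|\le s/100\quad\text{whenever }d(y)\le s\le20\ell.
\end{equation}

We verify \eqref{carleson}. If $r\le d(y)$, then $|\psi(y_{r^2})-\psi(y)|\le Cr^2/d(y)$. If $r\ge\ell$, then $|\psi(y_{r^2})-\psi(y)|\le C\ell$. These ranges contribute at most $C$ to the inner integral in \eqref{carleson}. It remains to consider $d(y)<r<\ell$.

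Put $y'=y_{r^2}$. For $0\le\tau\le r^2$, we have $d(y_\tau)\le2r$ and $|\psi(y_\tau)-\psi(y)|\le r/100$. Take $a\in\psi(y)+[4r,5r]$ and $b=a+5r$. Then both $a-\psi(y_\tau)$ and $b-\psi(y_\tau)$ lie in $[3r,11r]$. Let $\lambda_y$ and $\lambda_{y'}$ be the affine functions of $h$ that agree with $W(y,\cdot)$ and $W(y',\cdot)$, respectively, at $h=a$ and $h=b$. By \eqref{height}, their slopes lie in $[1/2,2]$.

If $f$ vanishes at $a$ and $b$, and $h_0<a$, then $|f(h_0)|\le\int_{h_0}^b(h-h_0)|f''(h)|\,dh$. Apply this to $W(y,\cdot)-\lambda_y$ with $h_0=\psi(y)+d(y)$, taking a limit if $d(y)=0$. Together with \eqref{height}, it gives $|\lambda_y(\psi(y))|\le CJ(y,r)$ for a.e.~$y$, where
$$J(y,r)=\mathbf 1_{\{d(y)\le2r\}}\Big(d(y)+\int_{d(y)}^{11r}s\,|W_{nn}(y,\psi(y)+s)|\,ds\Big).$$
The same bound holds at $y'$. Consequently,
\begin{align*}
\tfrac12|\psi(y')-\psi(y)|&\le|\lambda_{y'}(\psi(y'))|+|\lambda_y(\psi(y))|+|(\lambda_{y'}-\lambda_y)(\psi(y))|\\
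&\le CJ(y',r)+CJ(y,r)+C\sum_{h\in\{a,b\}}|W(y',h)-W(y,h)|.
\end{align*}
Write the last differences as integrals of $W_t$, average over $a$, and use the Cauchy--Schwarz inequality. We obtain
\begin{equation}\label{increment}
|\psi(y')-\psi(y)|^2\le CJ(y',r)^2+CJ(y,r)^2+Cr\int_0^{r^2}\!\!\int_{3r}^{11r}W_t(y_\tau,\psi(y_\tau)+s)^2\,ds\,d\tau.
\end{equation}

Fix a ball $I_R$, and put $R'=\min\{R,\ell\}$. Integrate \eqref{increment} against $r^{-3}\,dr\,dy$ over $y\in I_R$ and $d(y)<r<R'$, and translate in time to replace $y'$ and $y_\tau$ by $y$. The terms $d(y)^2$ contribute at most $CR^{n+1}$. For the other part of $J$, use Hardy's inequality in the form
$$\int_0^{R'}\Big(\int_0^{11r}s\,f(s)\,ds\Big)^2\frac{dr}{r^3}\le C\int_0^{11R'}s\,f(s)^2\,ds.$$
For the last term in \eqref{increment}, use Fubini's theorem and recall that $s\ge d(y_\tau)$ there. The total is at most
$$CR^{n+1}+C\int_{I_{2R}}\int_{\{d(y)\le s\le11R'\}}s\,\big(W_{nn}^2+W_t^2\big)(y,\psi(y)+s)\,ds\,dy.$$
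On the region of integration, $s\le2W$ by \eqref{height}. That region lies in a ball of radius $CR'$ centered on $K$. By Lemma \ref{square}, the integral is at most $CR^{n+1}$. Thus \eqref{carleson} holds, and the graph of $\psi$ is regular by Lemma \ref{test}.
\end{proof}

\section{Linear growth and the one-phase theorem}\label{sec:one}

The next two lemmas give a dichotomy resembling Bourgain's alternative at the exponent $n+1$. At $\omega$-a.e.~point, either the upper density of $\omega$ is infinite, which happens only on an $\Haus^{n+1}$ null set, or the Green function grows at most linearly. As in \cite[Lemma 5.1]{BG}, the tool is the heat potential of a Frostman measure.

\begin{lemma}[Frostman measures see zeros of $G$]\label{frostman}
Let $\eta$ be a measure with compact support in $\RR^{n+1}\setminus\Omega$. Suppose that $\eta(B_r(z))\le Mr^{n+1}$ for all balls. Then $G=0$ $\eta$-a.e.
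\end{lemma}

\begin{proof}
Put $w=\Gamma*\eta$. The growth condition gives
\begin{equation}\label{tail}
\int_{B_r(z)}\|z-\zeta\|^{-n}\,d\eta(\zeta)\le CMr.
\end{equation}
Hence $w$ is continuous on $\RR^{n+1}$. It vanishes at infinity and is a temperature in $\Omega$. Therefore $w(P)=\int w\,d\omega$. By \eqref{green} and Fubini's theorem, this says that $\int G\,d\eta=0$. Now recall that $G\ge0$.
\end{proof}

\begin{lemma}[linear growth]\label{growth}
Let $u\ge0$ be a subtemperature in $B_8$ with Riesz measure $\mu$. Let $F\subset B_1$ be a nonempty compact set on which $u=0$. Suppose that $\mu(B_r(z))\le Mr^{n+1}$ for all $z\in F$ and $r\le1$. Then $u\le Kd_F$ in $B_4$ for some $K<\infty$.
\end{lemma}

\begin{proof}
Constants may depend on $u$ and $M$. Since $u$ is bounded on $B_4$, it suffices to show that $u\le Cr$ on $B_r(z)$ for $z\in F$ and $r\le1/4$. By (S2), $h=u+\Gamma*(\mu\res B_6)$ is a temperature in $B_6$. Put
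$$h_r=u+\Gamma*(\mu\res B_{4r}(z))=h-\Gamma*\big(\mu\res(B_6\setminus B_{4r}(z))\big).$$
The first expression shows that $h_r\ge u\ge0$ and, as in \eqref{tail}, that $h_r(z)\le Cr$. The second shows that, on $B_r(z)$,
$$|D^2h_r|+|\partial_th_r|\le C+C\int_{B_6\setminus B_{4r}(z)}\|\zeta-z\|^{-n-2}\,d\mu(\zeta)\le C/r.$$
Thus $|h_r(z+(X,t))-\nabla h_r(z)\cdot X|\le Cr$ for $(X,t)\in B_r$. Since $h_r\ge0$, this forces $|\nabla h_r(z)|\le C$. Hence $u\le h_r\le Cr$ on $B_r(z)$.
\end{proof}

\begin{theorem}[zero sets of subtemperatures]\label{sub}
Let $u\ge0$ be a subtemperature in an open set, with Riesz measure $\mu$. Put $E=\{u=0\}\cap\Reg(\mu)$. Then $\mu\res E$ is rectifiable, and $\mu$ is flat at $\mu$-a.e.~point of $E$.
\end{theorem}

\begin{proof}
Absolute continuity follows from Lemma \ref{density}(b). Up to a $\mu$ null set, $E$ is a countable union of compact sets $F$, each of which satisfies the hypotheses of Lemma \ref{growth} after a translation and dilation. Fix one of them. Lemma \ref{majorant}, with $\phi=K\phi_F$, gives a tame function $W$ on $B_1$ with $u\le W\le2Kd_F$. Let $\nu=\LL W$. By Lemma \ref{kato}, applied to $W-u$ and to compact subsets of $F$, we have $\nu\ge\mu$ on $F$.

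No point of $F$ belongs to $Z(W)$. Otherwise, $u\le W$ and (S1) would give $\Theta^*(\mu,z)=0$ at that point. By Proposition \ref{wedge}, $\mu$-a.e.~point of $F$ is a wedge point of $W$. By Proposition \ref{graphs}, $\mu\res F$ is carried by countably many regular graphs.

Finally, $\mu\res F\ll\nu$. By Lemma \ref{density}(a), at $\mu$-a.e.~$z\in F$ there is $f(z)>0$ with $|\mu-f(z)\nu|(B_r(z))=o(r^{n+1})$. Since $\nu$ is flat at wedge points, $\mu$ is flat at $\mu$-a.e.~point of $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Up to an $\omega$ null set, $\Reg(\omega)$ is a countable union of compact sets $F\subset\partial\Omega$ such that $\omega\res F$ satisfies the hypothesis of Lemma \ref{frostman}. Hence $G=0$ $\omega$-a.e.~on $\Reg(\omega)$. Applying Theorem \ref{sub} to the Green pair, we find that
\begin{equation}\label{regpart}
\omega\res\Reg(\omega)\text{ is rectifiable.}
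\end{equation}
Under the hypotheses of (i), $\omega(E\setminus\Reg(\omega))=0$ by Lemma \ref{density}(b).
\end{proof}

\section{The two-phase theorem}\label{sec:two}

In view of \eqref{regpart}, we must show that the upper density is finite and positive at almost every point of mutual absolute continuity. We first show that the two phases cannot fall far out of balance. If one phase fills most of a ball, then it acts as a dense field of obstacles for the other, as in the second alternative of \cite[Lemma 5.3]{BG}. Here this state persists at all smaller scales.

\begin{lemma}[two-phase alternative]\label{alt}
There is $\epsilon_0>0$, depending only on $n$, with the following property. Let $u,\hat u\ge0$ be subtemperatures in $B_2$ with Riesz measures $\mu,\hat\mu$. Suppose that $u\hat u=0$ a.e.~and that $\mu(B_s)\le2\hat\mu(B_s)$ for all $s\le1$. Then
$$\fint_{B_1}(|u-1|+\hat u)>\epsilon_0\qquad\text{or}\qquad\hat\mu(B_s)=O(s^{n+3})\ \text{ as }s\to0.$$
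\end{lemma}

\begin{proof}
Suppose that the first alternative fails. Let $0<\theta<1/8$ be chosen below. We define numbers $c_i$ inductively, starting with $c_0=1$, and put
$$a_i=\fint_{B_{\theta^i}}|u-c_i|,\qquad b_i=\fint_{B_{\theta^i}}\hat u.$$
Assume that $c_i\ge1/2$, and rescale $B_{\theta^i}$ to $B_1$. By (S1), $\mu(B_{1/2})\le2\hat\mu(B_{1/2})\le Cb_i$. Hence the potential $\Gamma*(\mu\res B_{1/2})$ has integral at most $Cb_i$ over $B_1$. The temperature $h=u+\Gamma*(\mu\res B_{1/2})$ therefore satisfies $\fint_{B_{1/2}}|h-c_i|\le C(a_i+b_i)$. Put $c_{i+1}=h(0)$. Interior estimates give
$$|c_{i+1}-c_i|\le C(a_i+b_i),\qquad a_{i+1}\le C\theta(a_i+b_i)+C\theta^{-n-2}b_i.$$
Moreover, $\hat u\le Cb_i$ on $B_{1/2}$, and $\hat u$ vanishes a.e.~outside $\{u=0\}$. That set occupies at most a fraction $2a_i$ of $B_1$. Thus $b_{i+1}\le C\theta^{-n-2}a_ib_i$.

Fix $\theta$ small enough that, for some $C_1=C_1(n)\ge1$,
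$$a_{i+1}\le\tfrac12a_i+C_1b_i,\qquad b_{i+1}\le C_1a_ib_i,\qquad|c_{i+1}-c_i|\le C_1(a_i+b_i).$$
If $\epsilon_0$ is small, induction gives $a_i\le4C_1(3/4)^i\epsilon_0$, $b_i\le\theta^{3i}\epsilon_0$, and $c_i\ge1/2$ for all $i$. By (S1), $\hat\mu(B_s)=O(s^{n+3})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $(u,\mu)$ and $(\hat u,\hat\mu)$ be the Green pairs of $\omega$ and $\hat\omega$, and replace $E$ by its reflection. Then $u\hat u=0$ a.e. By symmetry and \eqref{regpart}, it suffices to prove that $0<\Theta^*(\mu,\cdot)<\infty$ $\mu$-a.e.~on $E$.

Let $f$ be the density of the absolutely continuous part of $\hat\mu$ with respect to $\mu$. It is positive $\mu$-a.e.~on $E$. By Lemma \ref{density} and the theorems of Lusin and Egorov, $\mu$-almost all of $E$ is a countable union of compact sets $F$ with the following properties.
\begin{itemize}
\item The function $f$ is positive and continuous on $F$.
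\item As $s\to0$, $|\hat\mu-f(y)\mu|(B_s(y))=o(\mu(B_s(y)))$, uniformly for $y\in F$.
\item The conclusion of Lemma \ref{density}(c) holds at every point of $F$.
\item The set $F$ lies in a half-space $\{t>t_1\}$ on which $u$ and $\hat u$ are bounded subtemperatures.
\item On $F$, the function $\Theta^*(\mu,\cdot)$ is either identically zero or nowhere zero.
\end{itemize}
Fix such a set $F$ and a point $z\in F$ with $\mu(B_r(z)\setminus F)=o(\mu(B_r(z)))$. This holds for $\mu$-a.e.~$z\in F$. We will show that $\Theta^*(\mu,z)<\infty$ and that $\Theta^*(\mu,\cdot)$ is not identically zero on $F$. That will prove the theorem.

From now on, we restrict $u$ and $\hat u$ to $\{t>t_1\}$. Divide $\hat u$ by $f(z)$, so that
\begin{equation}\label{balance}
|\hat\mu-\mu|(B_s(y))=o(\mu(B_s(y)))\quad\text{as }s\to0\text{ and }y\to z\text{ within }F.
\end{equation}

\emph{Claim 1. Let $y_j\in F$, $y_j\to z$, and $s_j\to0$, and put $m_j=\sup_{B_{s_j}(y_j)}(u+\hat u)$. Suppose that the functions $u(y_j+\delta_{s_j}\cdot)/m_j$ and $\hat u(y_j+\delta_{s_j}\cdot)/m_j$ are locally uniformly bounded. Then, along a subsequence, they converge in $L^1_\loc$ to $v^+$ and $v^-$, where $v$ is a nonconstant temperature on $\RR^{n+1}$.}

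By (S3), there are nonnegative limits, and their product is zero. They are therefore the positive and negative parts of their difference $v$. By (S1), $v\ne0$, and the rescaled Riesz measures are locally bounded. By \eqref{balance}, $\LL v=0$. If $v$ were a nonzero constant, then for large $j$ we could apply Lemma \ref{alt} to the rescaled functions divided by $|v|$, interchanging them if $v<0$. By \eqref{balance}, this would give $\mu(B_s(y_j))=O(s^{n+3})$, contrary to the choice of $F$. This proves Claim 1.

\smallskip
We now choose the scales at which to blow up. Put $m(r)=\sup_{B_r(z)}(u+\hat u)$. This function is bounded, and $\limsup_{r\to0}r^{-3}m(r)=\infty$ by (S1) and Lemma \ref{density}(c). Hence there are $r_j\to0$ such that $r^{-3}m(r)\le2r_j^{-3}m(r_j)$ for all $r\ge r_j$. Claim 1 applies with $y_j=z$ and $s_j=r_j$. By (S4), the limit $v$ is a nonconstant polynomial.

There is a point at which $v=0$ and $\nabla v\ne0$. Otherwise $\nabla v^+$ would be locally Lipschitz, with $\LL v^+=\mathbf 1_{\{v>0\}}\LL v=0$. Then $v^+$, and likewise $v^-$, would be constant by (S4). Multiplying $r_j$ by a fixed factor, and rescaling $v$ accordingly, we may assume that such a point lies in $B_1$.

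Denote the rescaled functions by $u_j,\hat u_j$, the Riesz measure of $u_j$ by $\mu_j$, and the rescaled set $F$ by $F_j$. Then $0\in F_j$, and
\begin{equation}\label{blowup}
u_j+\hat u_j\le C(1+\|\cdot\|)^3,\qquad u_j\to v^+\text{ in }L^1_\loc,\qquad\mu_j(B_1\setminus F_j)\to0.
\end{equation}
Here and below, constants may depend on $v$ and on the fixed factor, but not on $j$.

\smallskip
\emph{Claim 2. There is $K<\infty$ such that $u_j\le Kd_{F_j}$ in $B_4$ for all large $j$.}

Suppose not. Along a subsequence, there are $y_j\in F_j\cap B_9$ and $0<s_j'\le8$ such that $M_j(s_j')/s_j'\to\infty$, where $M_j(s)=\sup_{B_s(y_j)}(u_j+\hat u_j)$. Choose $s_j\in[s_j',8]$ with
$$M_j(s)/s\le2M_j(s_j)/s_j\quad\text{for all }s\in[s_j',8].$$
Then $M_j(s_j)/s_j\to\infty$, and so $s_j\to0$ by \eqref{blowup}. Rescale $u_j$ and $\hat u_j$ about $y_j$ at scale $s_j$, and divide by $M_j(s_j)$. The resulting functions are at most $2R$ on $B_R$ for $1\le R\le8/s_j$. They are rescalings of $u$ and $\hat u$ about points of $F$ that tend to $z$. By Claim 1 and (S4), a subsequence converges to the positive and negative parts of $a\cdot X+b$, where $a\ne0$.

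Now apply Lemma \ref{mono} to $u_j$ and $\hat u_j$, with the origin moved to $y_j$. By \eqref{blowup}, $H$ and $\hat H$ are bounded on $(1,2)$. Hence $H(\tau)\hat H(\tau)\le C\tau^2$ for a.e.~$\tau<1$. After the second rescaling, for a.e.~fixed $\tau>0$ and all large $j$, the corresponding product is at most
$$C\tau^2\big(s_j/M_j(s_j)\big)^4,$$
which tends to $0$. Pass to a subsequence that converges a.e. By Fatou's lemma, $a\cdot X+b$ does not change sign. This contradicts $a\ne0$ and proves Claim 2.

\smallskip
Since $0\in F_j$, Claim 2 for a single $j$, together with (S1), shows that $\Theta^*(\mu,z)<\infty$.

\smallskip
\emph{Conclusion (the density does not vanish).} Suppose that $\Theta^*(\mu,\cdot)=0$ on $F$. By (S3), there are positive numbers $\epsilon_j\to0$ such that $u_j\le v^++\epsilon_j$ on $B_4$. Put
$$\ell_j=\tfrac12\Big(v+\sqrt{v^2+\epsilon_j^2}\Big)+\epsilon_j.$$
Then $\ell_j\ge u_j$ on $B_4$, and $\ell_j\to v^+$ uniformly. Since $\LL v=0$,
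$$\ell_j\,\LL\ell_j=\frac{\ell_j\,\epsilon_j^2\,|\nabla v|^2}{2(v^2+\epsilon_j^2)^{3/2}}\le|\nabla v|^2.$$
Thus the functions $\min\{\ell_j,K\phi_{F_j}\}$ are obstacles on $B_4$, with a constant independent of $j$. Lemma \ref{majorant} gives $L$-tame functions $W^{(j)}$ on $B_1$, with $L$ independent of $j$, such that
$$u_j\le W^{(j)}\le\min\{\ell_j,K\phi_{F_j}\}.$$
It follows that $W^{(j)}\to v^+$ locally uniformly in $B_1$. Put $\nu_j=\LL W^{(j)}$. By Lemma \ref{kato}, the measure $\eta_j=\nu_j-\mu_j\res F_j$ is nonnegative in $B_1$. By \eqref{blowup}, both $\nu_j$ and $\mu_j\res F_j$ converge weakly to $\LL v^+$ in $B_1$. Hence $\eta_j\to0$ weakly.

By Lemma \ref{density}(a), at $\mu_j$-a.e.~$y\in F_j\cap B_1$ we have $\nu_j(B_r(y))=O(\mu_j(B_r(y)))=o(r^{n+1})$. Every tangent of $W^{(j)}$ at such a point is a nonnegative Lipschitz temperature that vanishes at $0$. By (S4), it is zero. Thus $y\in Z(W^{(j)})$. Proposition \ref{limit}(c) now gives
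$$\DD W^{(j)}\le CL^2\,\nu_j\res\big(B_1\setminus Z(W^{(j)})\big)\le CL^2\eta_j.$$
By Proposition \ref{limit}(a), $\DD v^+\le0$ in $B_1$.

Finally, blow up $v^+$ at a point of $B_1$ where $v=0$ and $\nabla v=a\ne0$. By Proposition \ref{limit}(a) again, $\DD(a\cdot X)^+\le0$. This contradicts \eqref{example}.
\end{proof}

\section{Dimension drop on non-flat boundaries}\label{sec:drop}

Let $\partial\Omega$ be uniformly non-flat with constants $A,\beta$, and let $(u,\mu)$ be the Green pair of $\omega$. Let $\Sigma$ be the reflection of $\partial\Omega$, and put $\eta=\Haus^{n+1}\res\Sigma$. By \cite{HK}, there are constants $0<\vartheta,c<1$ and nested Borel partitions $\mathcal Q_k$ of $\Sigma$ such that each $Q\in\mathcal Q_k$ contains a point $z_Q$ with
$$\Sigma\cap B_{c\vartheta^k}(z_Q)\subset Q\subset B_{\vartheta^k/c}(z_Q).$$
In this section, constants may depend on $n$, $A$, and $\beta$. The following lemma plays the role of \cite[Lemma 5.3]{BG}.

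\begin{lemma}[loss in the square root sum]\label{loss}
There is an integer $m=m(n,A,\beta)\ge2$ with the following property. If $k\ge0$ is so large that $\vartheta^k$ is less than the distance from the pole to $\partial\Omega$, then for every $Q\in\mathcal Q_k$,
$$\sum_{R\in\mathcal Q_{k+m},\ R\subset Q}\mu(R)^{1/2}\eta(R)^{1/2}\le\Big(1-\frac1m\Big)\mu(Q)^{1/2}\eta(Q)^{1/2}.$$
\end{lemma}

\begin{proof}
Suppose that the inequality fails for every $m$, for some open set, pole, and cube. Translate and dilate so that $z_Q=0$ and $k=0$. Multiply $u$ by a constant so that $\mu(Q)=\eta(Q)$. Denote the results by $u_m$, $\mu_m$, $\eta_m$, and $\Sigma_m$. Then
$$\sum_R\big(\mu_m(R)^{1/2}-\eta_m(R)^{1/2}\big)^2\le C/m,$$
so $\sum_R|\mu_m(R)-\eta_m(R)|\to0$. The diameters of the cubes $R$ also tend to $0$. Along a subsequence, $\mu_m$ and $\eta_m$ therefore have a common weak limit $\eta_\infty$ in $B_c$. This measure is Ahlfors regular of dimension $n+1$ in $B_c$. Its support contains $0$ and is the local Hausdorff limit of the sets $\Sigma_m$.

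Choose $\xi\in C_c(B_c)$ with $0\le\xi\le1$ and $\xi=1$ on $B_{c/2}$. The function $h_m=u_m+\Gamma*(\xi\mu_m)$ is a nonnegative temperature in $B_{c/2}$. By Lemma \ref{frostman}, $u_m=0$ $\eta_m$-a.e. Put $\check\Gamma(z)=\Gamma(-z)$. For nonnegative $\chi\in C_c(B_{c/2})$, we get
\begin{equation}\label{pairing}
\int\chi h_m\,d\eta_m=\int\check\Gamma*(\chi\eta_m)\,\xi\,d\mu_m.
\end{equation}
By \eqref{tail}, the potentials $\check\Gamma*(\chi\eta_m)$ are uniformly bounded and converge locally uniformly to $\check\Gamma*(\chi\eta_\infty)$.

As in \cite{BG}, we now need a skip in time. A time slice has zero $\Haus^{n+1}$ measure. Hence the support of $\eta_\infty$ contains two points $z_1,z_2\in B_{c/2}$ with $z_1$ strictly earlier than $z_2$. By \eqref{pairing}, the infimum of $h_m$ over a small ball around $z_2$ is bounded in $m$. By Harnack's inequality, the functions $h_m$ are uniformly bounded on a small ball $B\subset B_{c/2}$ around $z_1$. Along a subsequence, they converge locally uniformly in $B$ to a temperature $h$.

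The function $u_\infty=h-\Gamma*(\xi\eta_\infty)$ is the limit of $u_m$ in $L^1_\loc(B)$. It is therefore a nonnegative subtemperature in $B$ with Riesz measure $\eta_\infty$. Passing to the limit in \eqref{pairing} gives $\int\chi u_\infty\,d\eta_\infty=0$ for all nonnegative $\chi\in C_c(B)$. By Theorem \ref{sub}, $\eta_\infty$ is flat at some point of $B$. By Ahlfors regularity, the rescalings of its support at that point converge to a vertical hyperplane in the local Hausdorff sense. Fixing a small scale and then taking $m$ large, we contradict the non-flatness of $\Sigma_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Define $\kappa>0$ by $\vartheta^{m\kappa}=1-1/m$. Fix $Q_0\in\mathcal Q_k$, with $k$ as in Lemma \ref{loss}. Let $\mathcal G_i$ be the family of cubes of $\mathcal Q_{k+im}$ contained in $Q_0$, and put $\ell_i=\vartheta^{im}$. Iterating the lemma, we obtain
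$$\sum_{Q\in\mathcal G_i}\mu(Q)^{1/2}\eta(Q)^{1/2}\le C\ell_i^\kappa.$$
Call $Q\in\mathcal G_i$ \emph{heavy} if $\mu(Q)\ge\ell_i^{-\kappa}\eta(Q)$. The cubes of $\mathcal G_i$ that are not heavy have total $\mu$ measure at most $C\ell_i^{\kappa/2}$. By the Borel--Cantelli lemma, $\mu$-a.e.~point of $Q_0$ lies in a heavy cube of $\mathcal G_i$ for all large $i$. The heavy cubes have diameter at most $C\ell_i$, and their number is $O(\ell_i^{\kappa-n-1})$. Hence the set of these points has Hausdorff dimension at most $n+1-\kappa$. Countably many cubes $Q_0$ cover $\Sigma$.
\end{proof}

The constant $\kappa$ comes from a compactness argument and is not explicit. We close with two questions that our method does not answer. The second concerns functions of variable sign, whereas Lemmas \ref{majorant} and \ref{square} depend on positivity.

\begin{question}
How does the best value of $\kappa$ in Theorem \ref{main}(iii) depend on $\beta$ as $\beta\to0$?
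\end{question}

\begin{question}
Let $E$ be a compact set with $\Haus^{n+1}(E)<\infty$ that meets every regular graph in an $\Haus^{n+1}$ null set. Is $E$ removable for Lipschitz caloric functions in the sense of \cite{MPT}?
\end{question}

\end{document}
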